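\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Co}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\tN}{\widetilde{\mathcal{N}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\mt}{\mathsf{t}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\codim}{codim}
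\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Nullities and weight cells of tilting modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the nullity of an indecomposable tilting module for a quantum group at a root of unity equals Lusztig's $a$-function in every type, and we determine all modified traces on thick ideals. For a reductive group in characteristic $p>h$ we classify weight cells and prime thick ideals in terms of reductive centralizers of nilpotent elements, proving a conjecture of Achar, Hardesty and Riche. For $SL_n$ the prime ideals correspond to the semisimple $n$-dimensional representations of $SL_2$, and the cells to the multiplicity-free ones. In particular, the description of modular thick ideals proposed by Heidersdorf and Wenzl fails for $n\geq 4$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Thick ideals and the nullity}
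We consider tilting modules for a quantum group at a root of unity $q$, or for a reductive group in characteristic $p$. A \emph{thick ideal} is a class of tilting modules closed under direct sums, direct summands and tensor products with arbitrary tilting modules. We write $\gen X$ for the thick ideal generated by $X$. Two indecomposable modules lie in the same \emph{weight cell} if they generate the same ideal, so every thick ideal is determined by the cells it contains. A proper thick ideal is \emph{prime} if its complement is closed under tensor products.

A tilting module $X\neq0$ lifts to a tilting module $X_R$ over a complete discrete valuation ring $R$, namely $\Co[[v-q]]$ or a ring of Witt vectors. Heidersdorf and Wenzl \cite{HW} introduced its \emph{nullity}
\[ \nul(X)=\min\{\operatorname{val}\Tr(f)\mid f\in\End(X_R)\}. \]
The modules of nullity at least $k$ form a thick ideal $N_k$. Dividing $\Tr$ by the $k$-th power of a uniformizer gives a modified trace on $N_k$.

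The main structural theorem of \cite[\S9.6]{HW} describes the thick ideals in quantum type $A$ and identifies the nullity with Lusztig's $a$-function there. The authors expect this equality in all types when the order of $q$ is large \cite[\S10.4]{HW}; see also \cite[Remark 5.5.5]{CEO}. They also propose a description of the thick ideals in modular type $A$ \cite[\S9.7]{HW}. We address both problems.

\subsection{The quantum case}
Let $\mathfrak g$ be simple with Coxeter number $h$. Let $q$ have odd order $\ell>h$, prime to $3$ in type $G_2$. By \cite{O1} a weight cell corresponds to a two-sided cell of the affine Weyl group, and hence to a nilpotent orbit.

\begin{theorem}[see Theorems \ref{thm:nullity} and \ref{thm:traces}]\label{A}
If an indecomposable tilting module $X$ belongs to the two-sided cell $\mathbf c$ and the nilpotent orbit $C$, then
\[ \nul(X)=a(\mathbf c)=\tfrac12\codim C, \]
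the codimension being taken in the nilpotent cone. The space of modified traces on a thick ideal has dimension equal to the number of its maximal weight cells.
\end{theorem}

\subsection{The modular case}
Let $G$ be connected reductive with simply connected derived group, over an algebraically closed field $\Bbbk$ of characteristic $p>h$. For a nilpotent orbit $C$ let $Z_C$ be the reductive centralizer of one of its points. Achar and Hardesty \cite{AH} labelled the indecomposable tilting modules with nonzero cohomology over the Frobenius kernel $G_1$ as $S(C,T)$, where $T$ is an indecomposable tilting $Z_C$-module.

\begin{theorem}[see Theorems \ref{thm:cells} and \ref{thm:primes}]\label{B}
Every weight cell contains a module $S(C,T)$, and $C$ is determined by the cell. We have $S(C,T')\in\gen{S(C,T)}$ if and only if $T'\in\gen T$. There are bijections
\begin{align*}
\{\text{weight cells of }G\}&\longleftrightarrow\coprod_C\{\text{weight cells of }Z_C\},\\
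\{\text{prime thick ideals of }G\}&\longleftrightarrow\coprod_C\{\text{prime thick ideals of }Z_C\}.
\end{align*}
\end{theorem}

Weight cells correspond to antispherical $p$-cells \cite{AHR1}, so this proves the conjecture of Achar, Hardesty and Riche \cite[Conjecture 5.5]{AHR2}. In type $A$ the recursion has a closed solution.

\begin{theorem}[see Section \ref{sec:A}]\label{C}
Let $p>n$. The prime thick ideals of $SL_n$ correspond to the semisimple $n$-dimensional $SL_2(\Bbbk)$-modules, and the weight cells to the multiplicity-free ones. For $n\geq4$ there are thick ideals which are not sums of the ideals proposed in \cite[\S9.7]{HW}. For $n=4$ the nullity is constant on an infinite strictly decreasing chain of weight cells.
\end{theorem}

Lusztig's $a$-function is strictly monotone on cells. So the last statement rules out a literal modular analogue of Theorem \ref{A}.

\subsection{Earlier work}
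Theorem \ref{A} rests on Bezrukavnikov's computation of the cohomology of quantum tilting modules \cite{B1} and on Ostrik's theorem about their dimensions \cite{O2}. The nullity involves the traces of all endomorphisms. We reduce it to a single trace by means of Duflo objects. These come from \cite{MM} and were applied to tilting modules in \cite{CEO}. The link between Duflo involutions and functions on nilpotent orbits is due to Ostrik \cite{O3} and Bezrukavnikov \cite{B2}.

In the modular case, Andersen \cite{An} studied weight cells and described those of $SL_3$. A recursive description for $GL_n$ was conjectured in \cite{AHR2}. Our inputs are the results of \cite{AR1,AHR1,AH} and local duality \cite{BIKP}. We also need that $S(C,T)$ has support variety $\overline C$ for all $p>h$. This form of the Humphreys conjecture was proved for $SL_n$ in \cite{Ha} and for large $p$ in \cite{AHR1}; see \cite{AR2} for its history. We derive it from \cite{AH} along the way, using minimal tilting complexes, whose relevance for thick ideals was pointed out in \cite{Gr}.

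\subsection{Structure of the article}
Section \ref{sec:prel} contains preliminaries, and Section \ref{sec:quantum} treats the quantum case. In Section \ref{sec:coh} we lift maps between cohomology groups to maps between modular tilting modules. Theorem \ref{B} is proved in Section \ref{sec:mod} and Theorem \ref{C} in Section \ref{sec:A}. Section \ref{sec:q} lists what remains open.

\section{Preliminaries}\label{sec:prel}

\subsection{Duflo objects}
The following lemma holds for tilting modules over the field and over $R$; compare the appendix of \cite{CEO}.

\begin{lemma}\label{duflo}
Let $X$ be indecomposable. There are an indecomposable summand $D$ of $X\otimes X^*$ and a nonzero map $u:\one\to D$ such that $\gen D=\gen X$ and every map $\one\to Y$ with $Y\in\gen X$ factors through $u$.
\end{lemma}

\begin{proof}
Decompose $X\otimes X^*$ into indecomposables. Under $\Hom(\one,X\otimes X^*)\cong\End(X)$, the components of the coevaluation correspond to endomorphisms with sum $\id_X$. As $\End(X)$ is local, one of them is invertible. So the coevaluation factors through the corresponding component $u:\one\to D$. Then $X$ is a retract of $D\otimes X$, and $\gen D=\gen X$. Finally, any map $\one\to X\otimes Y'$ factors through the coevaluation.
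\end{proof}

We call $D$ a \emph{Duflo object} of $X$.

\subsection{Support varieties}
Let $\mathfrak u$ be the small quantum group, respectively $G_1$. Let $\dot G$ be the simply connected complex group of $\mathfrak g$, respectively $G/G_1$. The cohomology ring of $\mathfrak u$ is the coordinate ring of the nilpotent cone $\N$ of $\dot G$, with linear functions in degree $2$ (see \cite[\S3]{AHR2}). Thus $H(M)=H^\bullet(\mathfrak u,M)$ is a graded $\dot G$-equivariant coherent sheaf on $\N$. The \emph{support variety} of $M$ is $\mathcal V(M)=\supp\Ext^\bullet_{\mathfrak u}(M,M)$. We have
\[ \supp H(M\otimes M')\subset\mathcal V(M\otimes M')\subset\mathcal V(M)=\mathcal V(M^*). \]
In particular, $\mathcal V$ is constant on weight cells.

\section{The nullity in the quantum case}\label{sec:quantum}

\subsection{Cells and cohomology}
Let $W$ be the affine Weyl group and $W_f$ the finite one. Let $W^+$ be the set of $x\in W$ which are minimal in $W_fx$. We use the following results of \cite{O1,B1,B2}, which are collected in \cite[\S\S2--4]{AHR2}.

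\begin{theorem}\label{input-q}
\begin{enumerate}
\item The support variety of an indecomposable tilting module is the closure of the orbit attached to its two-sided cell by Lusztig's bijection. Two such modules lie in the same weight cell if and only if their support varieties agree.
\item The indecomposable tilting modules with nonzero cohomology correspond to pairs $(C,L)$, with $L$ an irreducible equivariant vector bundle on the orbit $C$. The module of $(C,L)$ has support variety $\overline C$, and its cohomology is the total cohomology of the perverse coherent sheaf $IC(C,L)$. Its highest weight is $x\cdot0$ for an element $x$ of the extended affine Weyl group which does not depend on $\ell$.
\end{enumerate}
\end{theorem}

Put $a(C)=\frac12\codim C$. This is the value of the $a$-function on the cell of $C$ \cite{L4}. Let $D_C$ be the module attached to the trivial line bundle on $C$.

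\begin{lemma}\label{rankone}
We have $\dim\Hom(\one,D_C)=1$. Every Duflo object of a module in the cell of $C$ is isomorphic to $D_C$.
\end{lemma}

\begin{proof}
The normalization of $\overline C$ is Cohen--Macaulay \cite{P}. Push its structure sheaf to $\N$ and place it in degree $a=a(C)$. A boundary orbit has codimension $c\geq2a+2$. At its generic point the stalk of our complex lies in degree $a<c/2$, and the local cohomology in degree $c-a>c/2$. These conditions characterize $IC(C,\cO_C)$. Hence $H(D_C)\cong\Co[C]$.

Since $\dot G$ is linearly reductive, $H^n(\mathfrak u,D_C)^{\dot G}=\Ext^n(\one,D_C)$, and this vanishes for $n>0$. So $\Hom(\one,D_C)=\Co[C]^{\dot G}=\Co$.

Let $u:\one\to D$ be as in Lemma \ref{duflo} for a module in the cell of $C$. Then $H(D)\neq0$, so $D$ corresponds to a pair $(C,L)$. The nonzero map $\one\to D_C$ factors through $u$. The resulting map $H(D)\to\Co[C]$ has $1$ in its image, so it induces a nonzero map $L\to\cO_C$. Thus $L$ is trivial.
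\end{proof}

\subsection{A sum formula}
Write $V(\mu)$ and $H^0(\mu)$ for the Weyl module and the induced module, and $\chi(\mu)$ for the Weyl character. Let $t$ be the variable of the Hecke algebra, normalized by $H_s^{-1}=H_s+t-t^{-1}$. Let $\sum_yn_{y,x}N_y$ be the Kazhdan--Lusztig element of the antispherical module attached to $x\in W^+$. The $n_{y,x}$ have nonnegative coefficients \cite{LW}, and $(T(x\cdot0):V(y\cdot0))=n_{y,x}(1)$ by \cite{S1,S2}.

For a tilting module $T$ over $R$, let $\sigma_\mu(T)$ be the valuation of the determinant of the pairing
\[ \Hom(V_R(\mu),T)\times\Hom(T,H^0_R(\mu))\to\Hom(V_R(\mu),H_R^0(\mu))=R. \]
The next statement is a form of Andersen's sum formula for tilting modules (see \cite{AK}). We include the short proof.

\begin{proposition}\label{sum}
For $x,y\in W^+$ we have $\sigma_{y\cdot0}(T_R(x\cdot0))=n_{y,x}'(1)$.
\end{proposition}

\begin{proof}
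Put $T=T_R(x\cdot0)$, and let $K$ be the fraction field of $R$. Write $T_K=\bigoplus_\mu V_K(\mu)\otimes E_\mu$, and refine the dominance order to a total order. Intersecting $T$ with the sums over $\mu\geq\nu$ gives a Weyl filtration, with layers $V_R(\mu)\otimes M_\mu$. The sums over $\mu\leq\nu$ give a good filtration, with layers $H^0_R(\mu)\otimes M'_\mu$. Here
\[ M'_\mu=\Hom(V_R(\mu),T)\ \subset\ M_\mu=\Hom(T,H^0_R(\mu))^* \]
are lattices in $E_\mu$, and $M_\mu/M'_\mu$ has length $\sigma_\mu(T)$.

In each weight space, both associated graded lattices have the same determinant as $T$. Comparing them with $\bigoplus V_R(\mu)\otimes M'_\mu$ gives
\[ \sum_\mu\sigma_\mu(T)\chi(\mu)=\sum_\mu(T:V(\mu))\ch\bigl(H^0_R(\mu)/V_R(\mu)\bigr), \]
where the last character counts lengths. By the Jantzen sum formula \cite{AK}, this character for $\mu=y\cdot0$ is $\sum_r\chi(ry\cdot0)$, summed over the reflections $r\in W$ with $ry<y$. Hence
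\begin{equation}\label{eq:sum}
\sum_y\sigma_{y\cdot0}(T)\chi(y\cdot0)=\sum_yn_{y,x}(1)\sum_{ry<y}\chi(ry\cdot0).
\end{equation}

Expanding a reduced expression shows that
\[ \overline{H_y}\equiv H_y+2(t-1)\sum_{ry<y}H_{ry}\pmod{(t-1)^2}. \]
Differentiate the equality $\sum n_{y,x}(t)N_y=\sum n_{y,x}(t^{-1})\overline{N_y}$ at $t=1$, where we identify $N_eH_w$ with $\chi(w\cdot0)$. The result is \eqref{eq:sum} with $n'_{y,x}(1)$ in place of $\sigma_{y\cdot0}(T)$.
\end{proof}

\subsection{The $a$-function}

\begin{theorem}\label{thm:nullity}
Every indecomposable tilting module $X$ in the cell of $C$ has nullity $a(C)$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{duflo} to $X_R$ to get $u:\one\to D$. Its reduction is again a Duflo object, so $D$ is the lift of $D_C$. By Lemma \ref{rankone}, $\Hom(\one,D)$ and $\Hom(D,\one)$ have rank one, and $u$ generates the former. Let $u'$ generate the latter.

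Every trace on $X_R$ is a composite $\one\to X_R\otimes X_R^*\to\one$, and hence a multiple of $u'u$. On the other hand $u'u=\Tr_D(uu')$ and $D\in\gen{X_R}$. Therefore
\[ \nul(X)=\operatorname{val}(u'u)=\sigma_0(D). \]
By linkage, $D_C=T(x\cdot0)$ with $x\in W^+$. Since $n_{e,x}(1)=1$, we have $n_{e,x}=t^j$ for some $j$. Proposition \ref{sum} gives $\nul(X)=j$. Note that $x$, and hence $j$, is independent of $\ell$.

In terms of Kazhdan--Lusztig polynomials \cite{S1},
\[ n_{e,x}=t^{l(x)}\sum_{z\in W_f}(-1)^{l(z)}P_{z,x}(t^{-2}). \]
We have $\deg P_{z,x}\leq\deg P_{e,x}$ by \cite{BM}, and $l(x)-2\deg P_{e,x}\geq a(x)$ by \cite{L2}. So $j\geq a(C)$.

For the opposite inequality we may take $\ell$ to be a large prime. By \cite{O2} there is a module $Y\in\gen{D_C}$ whose dimension as a vector space is not divisible by $\ell^{a(C)+1}$. Since $Y\in N_j$, the quantum dimension of $Y_R$ is divisible in $\mathbb Z[v^{\pm1}]$ by the $j$-th power of the $\ell$-th cyclotomic polynomial. Setting $v=1$ shows that $\ell^j$ divides $\dim_\Co Y$. Hence $j\leq a(C)$.
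\end{proof}

\subsection{Modified traces}
A modified trace on a thick ideal $I$ is a family of linear forms $\mt_X$ on $\End(X)$, for $X\in I$, which is cyclic and compatible with partial traces \cite[\S3]{HW}. Let $\mt^C$ be the reduction of $(v-q)^{-a(C)}\Tr$. By Theorem \ref{thm:nullity} it is a nonzero modified trace on $\gen{D_C}$, and it vanishes on the indecomposable modules outside the cell of $C$.

\begin{theorem}\label{thm:traces}
Let $C_1,\dots,C_r$ label the maximal cells of a thick ideal $I$. The traces $\mt^{C_i}$, extended by zero, form a basis of the space of modified traces on $I$.
\end{theorem}

\begin{proof}
Let $\mt$ be a modified trace on $\gen D$, where $D=D_C$, and let $f\in\End(X)$ with $X\in\gen D$. The partial trace of $\mathrm{coev}\circ\mathrm{ev}\in\End(X\otimes X^*)$ is $\id_X$. Writing $(f\otimes1)\mathrm{coev}=gu$, we obtain
\[ \mt_X(f)=\mt_{X\otimes X^*}(g\,u\,\mathrm{ev})=\mt_D(u\,\mathrm{ev}\,g). \]
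As $\mathrm{ev}\,g$ is a multiple of $u'$, the trace $\mt$ is determined by $\mt_D(uu')$. So the space of modified traces on $I$ has dimension at most $r$.

Now let $C=C_i$, and extend $\mt^C$ by zero on all other indecomposable modules of $I$. By maximality, such a module generates an ideal which misses the cell of $C$. This gives compatibility with partial traces. For cyclicity, let $X$ lie in the cell of $C$, and let $f\in\End(X)$ factor through an indecomposable $Y\in I$ outside it. Since $X$ is a retract of $X\otimes D$, the map $f$ factors through $Y\otimes D\in\gen D$. This module has no summand in the cell of $C$, so $\mt^C_X(f)=0$. The $r$ traces so obtained are supported on different cells, and hence independent.
\end{proof}

\section{Cohomology of modular tilting modules}\label{sec:coh}

From now on $G$ is as in Theorem \ref{B}.

\subsection{Fibres}
Fix a nilpotent orbit $C$, a point $e\in C$ and an associated cocharacter $\phi$. Let $Z=Z_C$ be the centralizer of $e$ and $\phi$ in $\dot G$. It may be disconnected, but $p\nmid|Z/Z^\circ|$. Tilting $Z$-modules are therefore defined, have no higher extensions, and are closed under tensor products \cite[\S5.1]{AHR2}. For $X,Y\in D^b(\Rep G)$ put
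\[ [X,Y]=\Ext^\bullet_{G_1}(X,Y)\otimes_{\Bbbk[\N]}\Bbbk_e,\qquad F(Y)=[\Bbbk,Y]. \]
These are $Z$-modules, and $[X,Y]=F(Y\otimes X^*)$. The Yoneda product gives an equivariant composition on them. Classes can be tensored with identity maps, and $G$-maps give $Z$-invariant classes. The subgroup $\{(\phi(t),t)\}$ of $\dot G\times\mathbb G_m$ fixes $e$. It defines a grading $F(Y)=\bigoplus F^n(Y)$.

We will often use that an endomorphism of an indecomposable module $X$ is invertible as soon as it acts invertibly on some nonzero space such as $F(X)$ or $[X,X]$. Indeed it is then not nilpotent.

\subsection{Coherent sheaves}
Let $\pi:\tN\to\N$ be the Springer resolution. Write $\mathcal D(-)$ for the bounded derived category of $\dot G\times\mathbb G_m$-equivariant coherent sheaves. All functors are derived. The \emph{total degree} is the sum of the cohomological and the internal degree. The shift $\{1\}$ lowers the first and raises the second by one.

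\begin{theorem}\label{input-p}
\begin{enumerate}
\item \textup{(\cite{AR1}, \cite[\S9]{AHR1})} There is a triangulated functor $\Phi$ from $\mathcal D(\tN)$ to the derived category of the extended principal block of $G$, with $\Phi(\cO)=\Bbbk$ and $\Phi\circ\{1\}\cong\Phi$. There are natural isomorphisms of graded equivariant $\Bbbk[\N]$-modules
\[ \Ext^\bullet_{G_1}(\Phi\mathcal F,\Phi\mathcal G)\cong\Ext^\bullet_{\tN}(\mathcal F,\mathcal G), \]
where the right side is the nonequivariant $\Ext$, graded by total degree. Every tilting module $X$ of this block has the form $\Phi(\widetilde X)$.
\item \textup{(\cite{AH})} The indecomposable tilting modules $X$ with $H(X)\neq0$ are in bijection with the pairs $(C,T)$, where $T$ is an indecomposable tilting $Z_C$-module. For $X=S(C,T)$ one can choose $\widetilde X$ such that $\cS(C,T)=\pi_*\widetilde X$ is supported on $\overline C$ and restricts on $\N\setminus\partial C$ to the vector bundle on $C$ with fibre $T$. This bundle sits in degree $0$, and the unipotent radical of the stabilizer acts trivially on $T$.
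\item \textup{(\cite{AH})} The objects $\cS(C,T)\{n\}$, which include $\cO_\N$, satisfy $\Hom(\cS,\cS'[i])=0$ for $i>0$. Those supported on a given closed stable subset generate all complexes supported on it.
\end{enumerate}
\end{theorem}

Call a tilting module $Y$ \emph{$C$-bounded} if $C$ is not in the boundary of any orbit in $\supp H(Y)$. Then $H(Y)$ is, near $C$, a vector bundle on $C$. Its fibre $F(Y)=F^0(Y)$ is tilting, with one summand $T$ for each summand $S(C,T)$ of $Y$.

The first part of the next lemma is a standard silting argument, compare \cite{IY}.

\begin{lemma}\label{inv}
Let $U\subset\N$ be open and stable. Every morphism between the restrictions to $U$ of two objects $\cS,\cS'$ as in Theorem \ref{input-p}(3) extends to $\N$. If $Y$ is $C$-bounded, then $\Hom_G(\Bbbk,Y)\to F(Y)^Z$ is surjective.
\end{lemma}

\begin{proof}
The morphism is a fraction $\cS\leftarrow\mathcal Q\to\cS'$, where the cone $\cK$ of the first arrow is supported off $U$. By Theorem \ref{input-p}(3) there is a triangle $\cK'\to\cK\to\cK''$ whose outer terms are iterated extensions of objects $\cS''[i]$ supported off $U$, with $i\leq0$ for $\cK'$ and $i>0$ for $\cK''$. As $\Hom(\cS,\cK'')=0$, the map $\cS\to\cK$ factors through $\cK'$. So we may assume $\cK=\cK'$. Then $\Hom(\cK[-1],\cS')=0$, and $\mathcal Q\to\cS'$ factors through $\cS$.

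For the second claim we may assume $Y=S(C,T)$. An invariant vector of $T$ gives a morphism $\cO_\N\to\pi_*\widetilde Y$ over $\N\setminus\partial C$. Extend it to $\N$, pass to the adjoint $\cO_{\tN}\to\widetilde Y$, and apply $\Phi$.
\end{proof}

\subsection{Minimal complexes}
The category $D^b(\Rep G)$ is the bounded homotopy category of tilting modules, and likewise for $Z$. So each object is represented by a \emph{minimal} complex $P^\bullet$ of tilting modules, meaning that no component of a differential between indecomposable summands is an isomorphism.

\begin{lemma}\label{ss}
Let $M$ be represented by a bounded complex $P^\bullet$ of $C$-bounded tilting modules. Suppose that $H(M)$ is, near $C$, a vector bundle on $C$, possibly zero. Then $F^n(M)$ is naturally the $n$-th cohomology of $F(P^\bullet)$.
\end{lemma}

\begin{proof}
Restrict the spectral sequence $H^j(G_1,P^i)\Rightarrow H^{i+j}(G_1,M)$ to a neighbourhood of $C$. Its columns become equivariant vector bundles on $C$. The fibre of column $i$ is concentrated in total degree $i$. The differential $d_r$ has total degree $1$ and moves $r$ columns, so it vanishes for $r\geq2$.
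\end{proof}

\begin{lemma}\label{terms}
Let $P^\bullet$ be a minimal complex for $M$, and put $P=\bigoplus P^i$. Then $\mathcal V(P)\subset\supp\Ext^\bullet_{G_1}(P,M)$.
\end{lemma}

\begin{proof}
Suppose that a maximal orbit $C$ of $\mathcal V(P)$ is not in this support. The modules $P^i\otimes P^*$ are $C$-bounded, so the complex $[P,P^\bullet]$ is exact by Lemma \ref{ss}. As a bounded complex of tilting $Z$-modules it is contractible. Hence $[P,P^\bullet]^Z$ is exact.

By Lemma \ref{inv}, the nonzero algebra $B=[P,P]^Z$ is a quotient of $\End_G(P)$. The terms of $[P,P^\bullet]^Z$ are projective right $B$-modules with sum $B$. By minimality the differentials are given by elements of the radical. So the last nonzero term equals its own radical, contradicting Nakayama's lemma.
\end{proof}

\begin{proposition}\label{full}
Let $X=S(C,T)$. Then $\mathcal V(X)=\overline C$. For every $C$-bounded $Y$, the map $\Hom_G(X,Y)\to\Hom_Z(F(X),F(Y))$ is surjective.
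\end{proposition}

\begin{proof}
Let $j:\N\to\operatorname{Lie}\dot G$ be the inclusion. Put
\[ \cS=\pi_*\widetilde X,\qquad\widetilde M=(j\pi)^*j_*\cS,\qquad M=\Phi(\widetilde M). \]
The complex $\widetilde M$ is bounded because $\operatorname{Lie}\dot G$ is smooth. Since $\pi_*\cO=\cO$, we have $\pi_*\widetilde M=j^*j_*\cS$. The counit $j^*j_*\cS\to\cS$ yields by adjunction a map $\widetilde M\to\widetilde X$, and hence a map $s:M\to X$.

The cone $\N$ is a complete intersection, cut out by invariant polynomials of internal degrees at least $2$. Let $E$ be their span. Over $\N\setminus\partial C$ the complex $\cS$ is a sheaf, and the Koszul resolution shows that $j^*j_*\cS$ has cohomology $\cS\otimes\bigwedge^kE$ in degree $-k$. For $k>0$ its fibre has positive total degree. So each $F^n(M)$ is a sum of copies of $T$, and $s$ induces an isomorphism $F^0(M)\to T$.

Let $P^\bullet$ be a minimal complex for $M$. Its terms lie in the extended principal block, and $\widetilde M$ is supported over $\overline C$. By Theorem \ref{input-p}(1) and Lemma \ref{terms}, we have $\mathcal V(P^i)\subset\overline C$ for all $i$.

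The complex $F(P^\bullet)$ is minimal. Indeed, an invertible component $T'\to T'$ would come from an invertible component $S(C,T')\to S(C,T')$. By Lemma \ref{ss} its cohomology modules are tilting, so it is homotopy equivalent to its cohomology. Its differentials therefore vanish, and $F(P^0)=F^0(M)$. Represent $s$ by a map $s^0:P^0\to X$. Then $F(s^0)$ is an isomorphism. It follows that $P^0$ has a summand isomorphic to $X$ on which $s^0$ is invertible. In particular $\mathcal V(X)\subset\overline C$, and equality holds because $\supp H(X)=\overline C$.

For the second claim we may assume $Y=S(C,T')$. By Lemma \ref{inv}, a $Z$-map $\psi:T\to T'$ extends to a morphism $\cS\to\pi_*\widetilde Y$. Composing with the counit and using adjunction, we get $g:M\to Y$ with $F^0(g)=\psi\circ F^0(s)$. Represent $g$ by $g^0:P^0\to Y$. The composite of $g^0$ with a section of $s^0$ induces $\psi$.
\end{proof}

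\section{Thick ideals in the modular case}\label{sec:mod}

\subsection{Factoring through one module}
Keep $C$ fixed, and put $D=S(C,\Bbbk)$. By Lemma \ref{inv} there is a $G$-map $u:\Bbbk\to D$ whose class spans $F(D)$. We will show that near $C$ the module $S(C,T)$ behaves like a summand of ``$T\otimes D$''.

We need local duality for $G_1$. Let $\mathfrak p$ be the homogeneous prime ideal of $\overline C$, and $\mathcal I$ the graded injective hull of $\Bbbk[\N]/\mathfrak p$. For finite-dimensional modules $Y$ with $\mathcal V(Y)\subset\overline C$ there is, up to a fixed degree shift, an isomorphism
\begin{equation}\label{eq:LD}
\Ext^\bullet_{G_1}(Y,\Bbbk)_{\mathfrak p}\cong\Hom^\bullet_{\Bbbk[\N]}(H(Y),\mathcal I),
\end{equation}
natural with respect to all classes in $\Ext^\bullet_{G_1}(Y,Y')$. For $C\neq0$ this is the duality theorem of \cite{BIKP}. Here the modular character is trivial because $G_1$ is unimodular, and $\Gamma_{\mathfrak p}\Bbbk$ may be replaced by $\Bbbk_{\mathfrak p}$ because of the support condition on $Y$. For $C=0$ the module $Y$ is projective, and \eqref{eq:LD} is the identification of its coinvariants with its invariants.

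\begin{lemma}\label{AB}
Let $X=S(C,T)$, and identify $F(X)$ with $T$.
\begin{enumerate}
\item The $G$-map $1\otimes u:X\to X\otimes D$ is split injective.
\item There are $Z$-maps $A:T\to[D,X]$ and $B:T^*\to[X,D]$ with
\[ A(\alpha)\circ u=\alpha,\qquad B(\xi)\circ\alpha=\xi(\alpha)u\qquad(\alpha\in T,\ \xi\in T^*). \]
\item For dual bases $\alpha_i,\xi_i$, the class $\sum_iA(\alpha_i)\circ B(\xi_i)\in[X,X]$ comes from a $G$-automorphism of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Proposition \ref{full}, the module $X\otimes X^*$ is $C$-bounded, and there is a $G$-map $g:D\to X\otimes X^*$ such that $gu$ has the same class as the coevaluation. Let $r:X\otimes D\to X$ be adjoint to $g$. Then $r(1\otimes u)$ has class $1$ in the nonzero algebra $[X,X]$, so it is invertible. After modifying $r$ we may assume $r(1\otimes u)=\id_X$.

(2) Put $A(\alpha)=r\circ(\alpha\otimes1_D)$. Then $A(\alpha)\circ u=r\circ(1\otimes u)\circ\alpha=\alpha$.

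Contravariant duality \cite[II.2.12]{J} commutes with tensor products and fixes tilting modules up to isomorphism. Applied to (1), it gives $G$-maps $u':D\to\Bbbk$ and $r':X\to X\otimes D$ with $(1\otimes u')r'=\id_X$. For $\beta\in\Ext^\bullet_{G_1}(X,\Bbbk)$ put $\widetilde\beta=(\beta\otimes1_D)\circ r'$, so that $u'\circ\widetilde\beta=\beta$. The rule $(\beta,\alpha)\mapsto\widetilde\beta\circ\alpha$ defines a pairing
\[ H(X^*)\times H(X)\to H(D). \]
Over $\N\setminus\partial C$ this is an equivariant pairing of vector bundles on $C$, with values in a line bundle.

We claim that it is perfect. Let $\lambda_\beta$ be the functional attached to $\beta$ by \eqref{eq:LD}. By naturality, $\lambda_\beta(\alpha)=\pm\lambda_{u'}(\widetilde\beta\circ\alpha)$ for homogeneous classes. After localizing at $\mathfrak p$, the functional $\lambda_\beta$ determines $\beta$, and these functionals separate the points of $H(X)_{\mathfrak p}$. So the pairing is perfect at the generic point of $C$, and by equivariance at $e$. This gives a $Z$-isomorphism $T^*\cong[X,\Bbbk]$. We define $B$ by composing it with $\beta\mapsto\widetilde\beta$.

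(3) The class is $Z$-invariant. By Lemma \ref{inv} applied to $X\otimes X^*$, it comes from some $f\in\End_G(X)$. By (2) it acts as the identity on $T\neq0$, so $f$ is invertible.
\end{proof}

\begin{proposition}\label{key}
Let $X=S(C,T)$ and $X'=S(C,T')$.
\begin{enumerate}
\item For every $G$-module $M$, the $Z$-module $F(X\otimes M)$ is a summand of $T\otimes F(D\otimes M)$.
\item The $Z$-module $T\otimes T'$ is a summand of $F(X\otimes X')$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Consider the $Z$-maps $F(X\otimes M)\to T\otimes F(D\otimes M)\to F(X\otimes M)$ given by
\[ \gamma\mapsto\sum_i\alpha_i\otimes\bigl((B(\xi_i)\otimes1)\circ\gamma\bigr),\qquad\alpha\otimes\delta\mapsto(A(\alpha)\otimes1)\circ\delta. \]
Their composite is invertible by Lemma \ref{AB}(3).

(2) Map $T\otimes T'$ to $F(X\otimes X')$ by $\alpha\otimes\alpha'\mapsto(\alpha\otimes1)\circ\alpha'$. By Lemma \ref{AB}(1) there is a retraction $m:D\otimes D\to D$ of $u\otimes1$. Let $B'$ be the map of Lemma \ref{AB}(2) for $X'$. For $\gamma\in F(X\otimes X')$, the expression
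\[ m\circ(1_D\otimes B'(\xi'))\circ(B(\xi)\otimes1_{X'})\circ\gamma\ \in\ \Bbbk u \]
is bilinear in $\xi$ and $\xi'$. It thus defines a $Z$-map $F(X\otimes X')\to T\otimes T'$. For $\gamma=(\alpha\otimes1)\circ\alpha'$ the expression equals $\xi(\alpha)\xi'(\alpha')u$, so this map is a retraction.
\end{proof}

\subsection{Weight cells}

\begin{theorem}\label{thm:cells}
Every weight cell contains a module $S(C,T)$, and $\overline C$ is the support variety of all its members. We have $S(C,T')\in\gen{S(C,T)}$ if and only if $T'\in\gen T$. Hence the cells with support $\overline C$ form a partially ordered set isomorphic to the set of weight cells of $Z_C$.
\end{theorem}

\begin{proof}
A Duflo object has nonzero invariants, so it is of the form $S(C,T)$. Lemma \ref{duflo} and Proposition \ref{full} now give the first statement.

Suppose that $S(C,T')$ is a summand of $S(C,T)\otimes M$ with $M$ tilting. By Proposition \ref{key}(1), $T'$ is a summand of $T\otimes F(D\otimes M)$. The second factor is tilting because $D\otimes M$ is $C$-bounded. So $T'\in\gen T$.

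Conversely, let $T'$ be a summand of $T\otimes T''$ with $T''$ indecomposable and tilting. By Proposition \ref{key}(2), $T'$ is a summand of $F(Y)$, where $Y=S(C,T)\otimes S(C,T'')$. As $Y$ is $C$-bounded, $S(C,T')$ is a summand of $Y$.
\end{proof}

\subsection{Prime ideals}
For a thick ideal $\mathfrak q$ of tilting $Z_C$-modules put
\[ P(C,\mathfrak q)=\{X\mid S(C,T)\in\gen X\text{ implies }T\in\mathfrak q\}. \]
This is a thick ideal. By Theorem \ref{thm:cells} it contains $S(C,T)$ if and only if $T\in\mathfrak q$.

\begin{theorem}\label{thm:primes}
The map $(C,\mathfrak q)\mapsto P(C,\mathfrak q)$ is a bijection from the pairs with $\mathfrak q$ prime to the prime thick ideals of $G$.
\end{theorem}

\begin{proof}
Let $\mathfrak q$ be prime, and let $X,X'\notin P(C,\mathfrak q)$. Choose $S(C,T)\in\gen X$ and $S(C,T')\in\gen{X'}$ with $T,T'\notin\mathfrak q$. By Proposition \ref{key}(2), their tensor product has a summand $S(C,T'')$ with $T''\notin\mathfrak q$. So $X\otimes X'\notin P(C,\mathfrak q)$, and this ideal is prime. It determines $\overline C$, as the smallest support variety of a module outside it, and then it determines $\mathfrak q$.

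Conversely, let $P$ be prime. Choose an indecomposable $X_0\notin P$ with minimal support variety $\overline C$. By Theorem \ref{thm:cells}, the $T$ with $S(C,T)\in P$ are the indecomposable objects of a proper thick ideal $\mathfrak q$. Clearly $P\subset P(C,\mathfrak q)$. If $X\notin P$, then $X\otimes X_0$ has an indecomposable summand outside $P$. By minimality its support is $\overline C$, so its cell contains some $S(C,T)$ with $T\notin\mathfrak q$. Hence $P=P(C,\mathfrak q)$.

Finally, let $T,T'\notin\mathfrak q$ be indecomposable. Then $S(C,T)\otimes S(C,T')\notin P$. So for some tilting $M$, the module $S(C,T)\otimes S(C,T')\otimes M$ has a summand $S(C,T'')$ with $T''\notin\mathfrak q$. Applying Proposition \ref{key}(1) twice shows that $T''\in\gen{T\otimes T'}$. Thus $\mathfrak q$ is prime.
\end{proof}

\section{Modular tilting modules in type A}\label{sec:A}

Let $p>n$. Restriction identifies the thick ideals of $GL_n$ and $SL_n$ and preserves nullities, so we work with $G=GL_n$. If $C$ has $m_i$ Jordan blocks of size $i$, then $Z_C=\prod_iGL_{m_i}$. The indecomposable tilting modules of a product are the outer tensor products. So a cell, or a prime, of $Z_C$ is a tuple of cells, or primes, of its factors.

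\subsection{Solving the recursion}
Put $\rho=(n-1,\dots,1,0)$, $\St_r=T((p^r-1)\rho)$ and $\St=\St_1$. The Frobenius twist is denoted by $(-)^{(1)}$. Recall from \cite[II.E.9]{J} that
\begin{equation}\label{eq:St}
\St\otimes T(\lambda)^{(1)}\cong T((p-1)\rho+p\lambda).
\end{equation}
For $C=0$ we have $F(\St\otimes T^{(1)}\otimes M)=T\otimes F(\St\otimes M)$, which equals $T$ for $M=\St^*$. With Theorem \ref{thm:cells} this gives
\begin{equation}\label{eq:zero}
\gen{\St\otimes T^{(1)}}=\gen{S(0,T)}
\end{equation}
for every indecomposable tilting module $T$.

\begin{theorem}\label{thm:A}
The prime thick ideals of $GL_n$ are in bijection with the isomorphism classes of semisimple $n$-dimensional rational $SL_2(\Bbbk)$-modules. The weight cells are in bijection with the multiplicity-free ones.
\end{theorem}

\begin{proof}
Assign the trivial module $\Bbbk^n$ to the zero prime, and $\Bbbk$ to the only cell of $GL_1$. Any other prime or cell $x$ corresponds to an orbit $C$ and a tuple $(x_i)$ for $\prod GL_{m_i}$. We put
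\[ M(x)=\bigoplus_iL(i-1)\otimes M(x_i)^{(1)}. \]

This recursion terminates. If $C\neq0$, then all $m_i<n$. For $C=0$, note that every nonzero thick ideal contains some $\St_r$, since $\St_r$ is a summand of $T(\lambda)\otimes T((p^r-1)\rho-\lambda)$ for large $r$. By \eqref{eq:St} and \eqref{eq:zero}, passing from $x$ to $x_1$ lowers the least such $r$ by one.

By Steinberg's tensor product theorem, a semisimple $n$-dimensional module has a unique expression $\bigoplus_{i\leq n}L(i-1)\otimes M_i^{(1)}$ with $M_i$ semisimple. It is multiplicity-free if and only if all $M_i$ are. A nontrivial module can be untwisted only finitely often. Bijectivity follows by induction on $n$ and on this number of twists.
\end{proof}

\begin{example}
The cells of $SL_2$ are labelled by $L(p^r)$, and those of $SL_3$ by $L(2p^r)$ and $L(p^r)\oplus\Bbbk$, in agreement with \cite{An}. For $SL_4$ the labels are
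\[ L(3p^r),\quad L(2p^r)\oplus\Bbbk,\quad L(p^r+p^s),\quad L(p^r)\oplus L(p^s)\qquad(0\leq r<s). \]
\end{example}

In \cite[\S9.7]{HW}, regions $D_r(\lambda)$ are attached to integers $r\geq1$ and partitions $\lambda$ of $n$, and it is asked whether every thick ideal is a sum of these.

\begin{corollary}
For $n\geq4$ the answer is negative.
\end{corollary}

\begin{proof}
The regions with $r>1$ arise from Steinberg twists and consist of $G_1$-projective modules. There are finitely many regions with $r=1$. So sums of these regions produce only finitely many different sets of indecomposable modules with nonzero support. But the orbit $(n-2,1,1)$ has centralizer $GL_1\times GL_2$, and therefore supports infinitely many cells.
\end{proof}

\subsection{The nullity is not strictly monotone}
Let $n=4$ and $C=(2,1,1)$. The cells of $GL_2$ form a chain, the $r$-th one consisting of the modules whose $SL_2$-highest weight lies in $[p^r-1,p^{r+1}-1)$ \cite{An}. By Theorem \ref{thm:cells}, the cells with support $\overline C$ form a strictly decreasing chain $c_0>c_1>\cdots$.

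\begin{proposition}
The nullity is at most $7$ on every $c_r$. In particular it is constant for large $r$.
\end{proposition}

\begin{proof}
For $m\geq2$ put $\mu=p(m+2,2,1,0)-(3,1,-1,-3)$ and $X_m=T(\mu)$. This weight has the form $w\cdot0$ with $w$ minimal in its double coset for $W_f$, so $H(X_m)\neq0$ by \cite{AH}. The consecutive differences of $\mu+\rho$ are $pm-1,\,p-1,\,p-1$. By Shi's rule (see \cite[\S9]{HW}) and \cite{Ha}, we get $\mathcal V(X_m)=\overline C$. Thus $X_m=S(C,T_m)$ for some $T_m$.

We first show that $X_m$ moves arbitrarily far down the chain. Take $e$ to be a root vector for the simple root $\alpha_3$. Then $\gamma=\alpha_1^\vee$ is the coroot of $GL_2\subset Z$. Let $K$ be the Frobenius kernel of the root subgroup of $\alpha_3$, and put
\[ F_K(M)=H^\bullet(K,M)\otimes_{\Bbbk[\N]}\Bbbk_e. \]
This space is nonzero if $M$ is not free over $K$. It is graded by $\gamma$, which centralizes $K$. Restriction makes $[X,Y]$ act equivariantly from $F_K(X)$ to $F_K(Y)$. By Lemma \ref{AB}(3), the graded space $F_K(X_m)$ embeds in $T_m^{(1)}\otimes F_K(D)$.

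The $\alpha_3$-string through the highest weight of $X_m$ is a graded $K$-summand of dimension $p-1$ and $\gamma$-weight $pm-2$. It is not free, so this weight occurs in $F_K(X_m)$. Hence $T_m$ has a $\gamma$-weight $m+O(1)$, as required.

Next, $\gen{X_m}$ contains $T(\mu+\rho)$. By \eqref{eq:St} this is $\St\otimes T((m-1)\omega_1)^{(1)}$, up to a power of the determinant. Any $T(k\omega_1)$ has a one-dimensional summand over the Levi subgroup $GL_1\times GL_3$, so its support contains the orbit $(3,1)$. The orbits $(4)$ and $(3,1)$ have toral reductive centralizers and support one cell each. The first of these cells contains $\Bbbk$.

The module $Y=T((p-3)\omega_1)=\operatorname{Sym}^{p-3}\Bbbk^4$ has dimension $\binom p3$, which is divisible by $p$. So $Y$ lies in the second cell, and $Y\in\gen{T(k\omega_1)}$ for all $k$. By \eqref{eq:zero} and Theorem \ref{thm:cells}, $\gen{X_m}$ contains $\St\otimes Y^{(1)}$. This module has dimension $p^6\binom p3$, so its nullity is at most $7$. It lies in the ideal of every $c_r$, which proves the bound. The nullity is weakly increasing along the chain, so it is eventually constant.
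\end{proof}

\section{Questions}\label{sec:q}

\subsection{Small orders}
We have not treated $\ell\leq h$, even $\ell$, or $p\leq h$. For small $\ell$ the unit object can lie in a lower two-sided cell $\mathbf c_0$. Is the nullity then $a(\mathbf c)-a(\mathbf c_0)$?

\subsection{The order on modular cells}
Theorem \ref{thm:cells} gives all weight cells and the order among those with the same support. It does not determine the order between cells with different supports, which is needed for the full lattice of thick ideals. In type $A$, how can this order be read off from the $SL_2$-modules of Theorem \ref{thm:A}?

\subsection{The modular nullity}
We do not have a formula for the nullity in the modular case. In type $A$, let $\widetilde a(c)$ be the sum of the numbers $\frac12\codim C$ over all orbits met in the recursion for a cell $c$. Section \ref{sec:A} shows that the nullity is not $\widetilde a$, since $\widetilde a(c_r)=3+r$. Is it the minimum of $\widetilde a(c')$ over the cells $c'\leq c$?

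\begin{thebibliography}{AHR2}

\bibitem[AH]{AH} P. N. Achar, W. Hardesty, \emph{Silting complexes of coherent sheaves and the Humphreys conjecture}, arXiv:2106.04268.

\bibitem[AHR1]{AHR1} P. N. Achar, W. Hardesty, S. Riche, \emph{On the Humphreys conjecture on support varieties of tilting modules}, Transform. Groups 24 (2019).

\bibitem[AHR2]{AHR2} P. N. Achar, W. Hardesty, S. Riche, \emph{Conjectures on tilting modules and antispherical $p$-cells}, arXiv:1812.09960.

\bibitem[AR1]{AR1} P. N. Achar, S. Riche, \emph{Reductive groups, the loop Grassmannian, and the Springer resolution}, Invent. Math. 214 (2018).

\bibitem[AR2]{AR2} P. N. Achar, S. Riche, \emph{Tilting modules for reductive algebraic groups: characters and support varieties}, arXiv:2511.05063.

\bibitem[An]{An} H. H. Andersen, \emph{Cells in affine Weyl groups and tilting modules}, Adv. Stud. Pure Math. 40 (2004).

\bibitem[AK]{AK} H. H. Andersen, U. Kulkarni, \emph{Sum formulas for reductive algebraic groups}, Adv. Math. 217 (2008).

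\bibitem[BIKP]{BIKP} D. Benson, S. B. Iyengar, H. Krause, J. Pevtsova, \emph{Local duality for representations of finite group schemes}, Compos. Math. 155 (2019).

\bibitem[B1]{B1} R. Bezrukavnikov, \emph{Cohomology of tilting modules over quantum groups and $t$-structures on derived categories of coherent sheaves}, Invent. Math. 166 (2006).

\bibitem[B2]{B2} R. Bezrukavnikov, \emph{Perverse sheaves on affine flags and nilpotent cone of the Langlands dual group}, Israel J. Math. 170 (2009).

\bibitem[BM]{BM} T. Braden, R. MacPherson, \emph{From moment graphs to intersection cohomology}, Math. Ann. 321 (2001).

\bibitem[CEO]{CEO} K. Coulembier, P. Etingof, V. Ostrik, \emph{Tensor ideals of abelian type and quantum groups}, arXiv:2511.08859.

\bibitem[Gr]{Gr} J. Gruber, \emph{Tensor ideals for quantum groups via minimal tilting complexes}, arXiv:2211.10037.

\bibitem[Ha]{Ha} W. Hardesty, \emph{On support varieties and the Humphreys conjecture in type $A$}, arXiv:1507.00970.

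\bibitem[HW]{HW} T. Heidersdorf, H. Wenzl, \emph{Generalized negligible morphisms and their tensor ideals}, arXiv:1912.09457.

\bibitem[IY]{IY} O. Iyama, D. Yang, \emph{Silting reduction and Calabi--Yau reduction of triangulated categories}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem[J]{J} J. C. Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem[LW]{LW} N. Libedinsky, G. Williamson, \emph{The anti-spherical category}, Adv. Math. 405 (2022).

\bibitem[L2]{L2} G. Lusztig, \emph{Cells in affine Weyl groups II}, J. Algebra 109 (1987).

\bibitem[L4]{L4} G. Lusztig, \emph{Cells in affine Weyl groups IV}, J. Fac. Sci. Univ. Tokyo 36 (1989).

\bibitem[MM]{MM} V. Mazorchuk, V. Miemietz, \emph{Cell $2$-representations of finitary $2$-categories}, Compos. Math. 147 (2011).

\bibitem[O1]{O1} V. Ostrik, \emph{Tensor ideals in the category of tilting modules}, Transform. Groups 2 (1997).

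\bibitem[O2]{O2} V. Ostrik, \emph{Dimensions of quantized tilting modules}, arXiv:math/9902093.

\bibitem[O3]{O3} V. Ostrik, \emph{On the equivariant $K$-theory of the nilpotent cone}, arXiv:math/9911068.

\bibitem[P]{P} D. Panyushev, \emph{Rationality of singularities and the Gorenstein property for nilpotent orbits}, Funct. Anal. Appl. 25 (1991).

\bibitem[S1]{S1} W. Soergel, \emph{Kazhdan--Lusztig polynomials and a combinatoric for tilting modules}, Represent. Theory 1 (1997).

\bibitem[S2]{S2} W. Soergel, \emph{Character formulas for tilting modules over Kac--Moody algebras}, Represent. Theory 2 (1998).

\end{thebibliography}

\end{document}
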